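# The moduli space of stable surfaces is disconnected for all classical invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the moduli space of stable surfaces is disconnected for all positive integers $K^2$ and $\chi$ satisfying Noether's inequality, even after fixing the whole Hilbert function and $q=0$. This includes the invariants of Godeaux surfaces, I-surfaces and quintics. The number of connected components grows at least exponentially in $K^2$, and each component we find contains a surface whose singularities are all smoothable.

In the smallest case we obtain a stable Godeaux surface with infinite fundamental group.

## 1. Introduction

The moduli space of stable curves of given genus is connected. The moduli space of surfaces of general type with $K^2=a$ and $\chi=b$ is often disconnected, but its components can meet in the compactification $\overline{\mathfrak M}_{a,b}$ by stable surfaces [KSB88, Kol23]. So one may ask for which invariants the compactification is connected.

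Some distinctions should be set aside. The Hilbert function and the irregularity are locally constant, and certain non-smoothable singularities persist for local reasons. We therefore work in the open and closed subspace $\overline{\mathfrak M}{}^{\,0}_{a,b}$ of surfaces with
$$q(X)=0,\qquad \chi(\omega_X^{[m]})=b+\tbinom m2\,a\quad\text{for all }m .$$
We count only components containing a *locally smoothable* surface, that is, one whose singularities all admit $\mathbb Q$-Gorenstein smoothings.

Separate components are known for special invariants, for instance from rigid surfaces and from surfaces isogenous to a product [vO06]. For small invariants and near the Noether line, the evidence has pointed the other way. The two families of Horikawa surfaces are joined through stable surfaces [RR24], and the extra irreducible component of $\overline{\mathfrak M}_{1,3}$ studied in [CFPRR23] meets the classical one. An irreducible component of non-smoothable Godeaux surfaces was found in [Rol16], but it was not shown to be a connected component. To our knowledge, connectedness was undecided for Godeaux surfaces, I-surfaces and quintics, where $(a,b)=(1,1),(1,3),(5,5)$.

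**Theorem A.** *Let $a,b$ be positive integers with $a\ge 2b-6$. Then $\overline{\mathfrak M}{}^{\,0}_{a,b}$ is disconnected. More precisely:*

1. *One connected component contains a Gorenstein surface, and another consists entirely of reducible, non-Gorenstein surfaces.*
2. *The number of connected components is at least $\lfloor a/2\rfloor+1$. It is also at least $\frac12\binom{2r}{r}$, where $r=\lfloor a/4\rfloor$.*

*Each of the components counted here contains a locally smoothable surface.*

By Noether's inequality this covers the pair $(K^2,\chi)$ of every minimal surface of general type.

The proof is given in Section 5. The components are distinguished by double curves which are rational with exactly three orbifold points. If the two self-intersection numbers of such a curve have negative sum, it cannot be smoothed (Section 3). This is a form of the obstruction of Friedman [Fri83]; see [Hac04] for orbifold double curves and [Rol16] for its use in producing irreducible components. To obtain *connected* components one must control all degenerations as well. The key point, proved in Section 4, is that such a curve survives unchanged in every stable limit, whatever happens to the rest of the surface.

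The surfaces are constructed in Section 2. K3 surfaces attached along orbifold curves of this kind appear, in smoothable surfaces, in [GPSZ24]. Planes glued along four lines were used for geography in [LR16]. Section 6 looks at the Godeaux case. We work over $\mathbb C$.

## 2. The surfaces

We use Kollár's gluing theorem [Kol13, Thm. 5.13]. It says that normalisation gives a bijection between (possibly disconnected) stable surfaces $X$ and triples $(\bar X,\bar B,\tau)$ where:

- $(\bar X,\bar B)$ is a projective log canonical pair with $\bar B$ reduced and $K_{\bar X}+\bar B$ ample;
- $\tau$ is a generically free involution of the normalisation $\bar B^\nu$ which preserves the different.

The surface $X$ is the quotient of $\bar X$ by the relation generated by $\tau$, and $K_X$ pulls back to $K_{\bar X}+\bar B$.

The components of $(\bar X,\bar B)$ will be called *blocks*, and $(K+\bar B)^2$ is the *volume* of a block. We use three kinds. The first is the *plane*: $\mathbb P^2$ with four general lines, of volume $1$. The other two contain the following configuration.

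A *star* on a smooth surface $V$ is a transversal tree of six smooth rational curves, consisting of a central $(-2)$-curve $D$ and three arms. One arm is a single $(-2)$-curve. Each of the other two has two curves, whose negative self-intersections, read from the centre, are $[3,2]$ or $[2,3]$. The *type* $s\in\{0,1,2\}$ is the number of arms $[3,2]$.

Contracting an arm with continued fraction $n/\alpha$ gives the singularity $\frac1n(\alpha,1)$ in coordinates $(x,z)$, and the image of $D$ is $\bar D=(x=0)$. Let $\Gamma$ be the $\mathbb Q$-divisor on the star with coefficient $1$ on $D$ and the following coefficients on the arms.

| arm | singularity | coefficients in $\Gamma$ |
|---|---|---|
| $[2]$ | $\frac12(1,1)$ | $\frac12$ |
| $[3,2]$ | $\frac15(2,1)$ | $\frac45,\ \frac25$ |
| $[2,3]$ | $\frac15(3,1)$ | $\frac45,\ \frac35$ |

Let $B$ be a possibly empty simple normal crossing curve disjoint from the star, and put $L=K_V+B+\Gamma$. Then $L$ has degree $0$ on the arms and degree $\frac1{10}$ on $D$. So $L$ is the pullback of $K+B+\bar D$ from the contracted surface, and this pair is log canonical. We have $(K_V+B)\Gamma=\frac{6+s}5$, and each arm contributes $\alpha/n$ to $\bar D^2$. Hence
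$$L^2=(K_V+B)^2+\frac{13+2s}{10},\qquad \bar D^2=-\frac32+\frac{6-s}5 .\tag{1}$$

**Lemma 2.1.** *Each of the following transversal configurations of $(-2)$-curves exists both on a K3 surface and on an Enriques surface:*

- *(a) a triangle together with three disjoint curves, each meeting it exactly once, one on each side;*
- *(b) a pentagon together with a curve meeting it exactly once.*

*Proof.* Consider the pencil spanned by a triangle of lines and a smooth cubic transversal to each side. If the cubic avoids the vertices, the resulting rational elliptic surface has a fibre $I_3$ and three disjoint sections meeting its three components. If the cubic contains exactly two vertices, we get a fibre $I_5$ and a section. In both cases the double cover branched in two smooth fibres is the required K3 surface.

For Enriques surfaces we use the standard representation as a quotient of a double quadric [BHPV04, V.23]. In affine coordinates $(x,y)$ on $\mathbb P^1\times\mathbb P^1$ put
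$$G=(1+x^2)(y^2-1)+xy,\qquad F=G^2+\lambda x^k(y^2-1)(y^2-4),$$
where $k\in\{2,4\}$ and $\lambda$ is general. We regard $F$ as a form of bidegree $(4,4)$.

The curve $G=0$ is transversal to the lines $x=0,\infty$ and $y=\pm1,\pm2$. By Bertini's theorem, $F=0$ is thus smooth away from $(0,\pm1)$ and, if $k=2$, the points $(\infty,\pm1)$.

Near $(0,\pm1)$ the functions $G,x$ are coordinates, and $F=G^2+x^k(G-xy)\cdot(\text{unit})$. Completing the square turns $w^2=F$ into
$$uv=x^{k+1}\cdot(\text{unit}),\qquad u\equiv w+G,\quad v\equiv w-G\pmod{x^k}.\tag{2}$$
For $k=2$ the same holds at $(\infty,\pm1)$, by the symmetry $x\mapsto1/x$. So the minimal resolution of $w^2=F$ is a K3 surface.

The involution $\iota(x,y,w)=(-x,-y,-w)$ is free, because $F$ does not vanish on $\{0,\infty\}^2$. Its quotient is an Enriques surface. By (2), the fibre $x=0$ of the K3 surface is a cycle of $2k+2$ curves. As $\iota$ is free, it rotates this cycle by half a turn, and the image is a cycle of $k+1$ curves.

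For $c=\pm1,\pm2$ we have sections $\Sigma_c^\pm=(y=c,\ w=\pm G)$ of the fibration $x$, with $\iota\Sigma_c^\pm=\Sigma_{-c}^\mp$. Sections with different $c$ are disjoint. So each of them maps to a smooth rational curve meeting the image cycle exactly once. For $k=4$ this gives (b).

Let $k=2$. Before resolving, $\Sigma_1^+$ and $\Sigma_1^-$ meet only over $(0,1)$ and $(\infty,1)$. Since $G(x,1)=x$, the functions $(u,v)$ vanish there to orders $(1,2)$ on one section and $(2,1)$ on the other. So the two sections meet different exceptional curves and become disjoint. The section $\Sigma_2^+$ meets a non-exceptional component of the fibre. The images of these three sections give (a). ∎

**Construction 2.2 (caps).** In configuration (a), blow up a vertex of the triangle. In (b), blow up the vertex of the pentagon opposite to the side meeting the extra curve. We obtain a surface $V$ with exceptional curve $E$ and a star, of type $2$ in case (a) and type $0$ in case (b). Take $B=0$.

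Then $L\equiv E+\Gamma$ and $LE=\frac{1+s}5>0$. So $L$ is effective and non-negative on its components, hence nef, and $L^2>0$ by (1). A curve of $L$-degree $0$ outside the arms is disjoint from $E$ and from the star. By the Hodge index theorem and adjunction it is a $(-2)$-curve.

All curves of degree $0$ can therefore be contracted to rational singularities on a projective surface [Art62]. There $K+\bar D$ is ample by Nakai's criterion. We call this pair a *K3 cap* or an *Enriques cap*. Its volume is $\frac3{10}$ for type $0$ and $\frac7{10}$ for type $2$.

**Construction 2.3 (joints).** Let $\varphi$ be a rational function of degree $3$, unramified over $0,1,\infty$. In $\mathbb P^1\times\mathbb P^1$, fibred by the first coordinate $t$, consider the sections
$$C_0=(u=0),\quad C_\infty=(u=\infty),\quad B_1=(u=1),\quad B_2=(u=\varphi(t)).$$
The curve $B=B_1+B_2$ has three nodes. We keep the same names for strict transforms.

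Blow up the six points of $B_2\cap(C_0\cup C_\infty)$. Now $C_0$ and $C_\infty$ are $(-3)$-curves disjoint from $B$. There are six reducible fibres. Each consists of two $(-1)$-curves, one meeting $C_0$ and one meeting $C_\infty$, and both meeting $B$ once.

To *lower* a $(-1)$-curve in a fibre means to blow up its point on $B$. It becomes a $(-2)$-curve disjoint from $B$, with a new $(-1)$-curve attached. We continue in one of two ways.

- *Type 2.* Let $D$ be a general fibre. Blow up its two points on $B$ and lower one of the two new curves. Then lower the component meeting $C_0$ in one of the six reducible fibres, and the component meeting $C_\infty$ in another.
- *Type 1.* Lower both components of a reducible fibre, and let $D$ be the one meeting $C_0$. Lower the new curve attached to $D$. In another reducible fibre, lower the component meeting $C_0$.

The curves $C_0$, $C_\infty$ and the four vertical $(-2)$-curves form a star of the stated type.

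We have only blown up smooth points of $B$, so $K_V+B$ is still the class of a fibre. Every vertical curve outside the star meets the star. Hence $L$ is positive on all curves except the arms, and contracting the arms gives a block with boundary $B+\bar D$. We call it a *joint*. By (1) its volume is $\frac32$ for type $1$ and $\frac{17}{10}$ for type $2$.

**Construction 2.4.** Take finitely many planes, caps and joints, and pair off all their boundary curves by the following rules.

- A line or a curve $B_i$ is glued to another line or curve $B_j$, by any bijection between the three nodes on each.
- A central curve of type $s$ is glued to one of type $2-s$, matching $\frac12(1,1)$ with $\frac12(1,1)$ and $\frac15(2,1)$ with $\frac15(3,1)$.

These identifications preserve the different. Assuming that the result is connected, we obtain a stable surface $X$.

Each node of the boundary has two preimages in $\bar B^\nu$, and $\tau$ pairs off these preimages. So the nodes are arranged in cycles. Let $\Delta$ be the cell complex with a vertex for each block, an edge for each glued pair of curves, and a $2$-cell for each cycle of nodes, attached along the corresponding edge path.

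**Proposition 2.5.** *The surface $X$ is locally smoothable. Its invariants are*
$$K_X^2=\sum\text{volumes},\qquad q(X)=b_1(\Delta),\qquad p_g(X)=b_2(\Delta)+\#\{\text{K3 caps}\},$$
*and $\chi(\omega_X^{[m]})=\chi(\mathcal O_X)+\binom m2K_X^2$ for all $m$.*

*Proof.* The singularities of $X$ are rational double points, double normal crossings, the images of the cycles of nodes, and points
$$(xy=0)\subset\tfrac1n(\alpha,-\alpha,1),\qquad n\in\{2,5\}.$$
The last ones are smoothed by $xy=t$. At a cycle of nodes the forms $\pm\frac{dx\wedge dy}{xy}$ on the sheets glue to a generator of $\omega_X$. Such a point is a degenerate cusp [KSB88, §4], and degenerate cusps are smoothable [Ste98].

The formula for $K_X^2$ is clear. Let $\pi\colon\bar X\to X$ be the normalisation and orient the cells of $\Delta$. Consider the complex of sheaves on $X$
$$0\to\mathcal O_X\to\pi_*\mathcal O_{\bar X}\to\bigoplus_{\text{edges}}\mathcal O_{\mathbb P^1}\to\bigoplus_{\text{2-cells}}\mathbb C\to0 .$$
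The middle map is the difference of the two restrictions, and the last map is the signed sum of the values along a cycle of nodes. The complex is exact, because functions on the two axes of a sheet extend to the sheet precisely when they agree at the origin.

The global sections of the last three terms form the cochain complex of $\Delta$. The blocks have rational singularities, so the only higher cohomology is $H^2=\mathbb C$ for each K3 cap. This gives $q$ and $p_g$.

For the Hilbert function, let $X^\dagger\to X$ be the normalisation along the glued central curves. Write their preimage as $D'\sqcup D''$, with one curve of each pair in $D'$. Put $L_m=\mathcal O(m(K_{X^\dagger}+D'+D''))$. In the charts $(xy=0)$ one sees that $L_m/\omega_X^{[m]}\cong L_m/L_m(-D')$ as sheaves on $X$. Hence $\chi(\omega_X^{[m]})=\chi(L_m(-D'))$.

The sheaf $L_m(-D')$ is invertible away from the quotient singularities on $D'\sqcup D''$. By Riemann–Roch for such singularities [Rei87, §8], its Euler characteristic is a polynomial in $m$ plus local terms. The form $\frac{dx}x\wedge dz$ has weight $1$, so the two points over a point $(xy=0)\subset\frac1n(\alpha,-\alpha,1)$ contribute
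$$\frac1n\sum_{\zeta^n=1,\ \zeta\ne1}\left(\frac{\zeta^{m+\alpha}}{(1-\zeta^\alpha)(1-\zeta)}+\frac{\zeta^{m}}{(1-\zeta^{-\alpha})(1-\zeta)}\right)=0 .$$
Thus $\chi(\omega_X^{[m]})$ is a quadratic polynomial with leading coefficient $K_X^2/2$. By Serre duality it equals $\chi(\mathcal O_X)$ at $m=0$ and at $m=1$, which determines it. ∎

It remains to see which complexes occur.

**Lemma 2.6.** *Let $n,j\ge0$ with $n+j\ge1$, and let $0\le p\le\lfloor n/2\rfloor+2$. Given $n$ planes and $j$ joints, one can glue all the lines and curves $B_i$ so that the resulting complex is connected, with $b_1=0$ and $b_2=p$.*

*Proof.* In a plane with lines $\ell_1,\dots,\ell_4$ and nodes $p_{ik}=\ell_i\cap\ell_k$, glue $\ell_3$ to $\ell_4$, fixing $p_{34}$. This creates a loop in the complex and a $2$-cell bounding it. There are two ways to do this.

- *Straight:* $p_{13}\mapsto p_{24}$ and $p_{23}\mapsto p_{14}$. The remaining nodes form three strands running from $\ell_1$ to $\ell_2$.
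- *Turning:* $p_{13}\mapsto p_{14}$ and $p_{23}\mapsto p_{24}$. One strand runs from $\ell_1$ to $\ell_2$, one returns to $\ell_1$, and one returns to $\ell_2$.

A joint has three strands running from $B_1$ to $B_2$. Arrange all $n+j$ pieces in a necklace, gluing each to the next.

If $p\le2$, take all planes straight, and let the permutation of the strands around the necklace have $p+1$ cycles. If $3\le p\le n$, take $p$ planes turning and connect their through strands. This gives one cycle around the necklace, and one between each two consecutive turning planes.

In both cases there are $n+j$ vertices, $2n+j$ edges and $n+p+1$ two-cells. The $n$ small loops bound, and some $2$-cell winds a non-zero number of times around the necklace. So $b_1=0$, and the Euler characteristic gives $b_2=p$.

Only the case $(n,p)=(2,3)$ remains. Glue two copies of a plane along all four lines by the identity. There are two vertices and four edges, and each of the six pairs of edges bounds a $2$-cell. So $b_1=0$ and $b_2=3$. Inserting joints along one of the lines only subdivides an edge. ∎

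## 3. Deformations

A *stable family* $f\colon\mathcal X\to T$ over a smooth curve is a flat projective morphism with stable fibres such that $K_{\mathcal X}$ is $\mathbb Q$-Cartier. Then $(\mathcal X,X_t)$ is semi-log-canonical for every $t$, the sheaves $\omega^{[m]}_{\mathcal X/T}$ commute with restriction to fibres, and stability is preserved by finite base change [Kol23, Ch. 2].

**Definition 3.1.** A *triangle curve* in a stable surface $X$ is a connected component $D\cong\mathbb P^1$ of the non-normal locus such that, at each point of $D$, the surface has the form
$$(xy=0)\subset\tfrac1n(\alpha,\beta,1),\qquad\gcd(\alpha\beta,n)=1,\tag{3}$$
with $n>1$ at exactly three points.

As $D$ is simply connected, its preimage in the normalisation consists of two disjoint curves $D'$ and $D''$. We put $\delta(D)=D'^2+D''^2$ and call $D$ *negative* if $\delta(D)<0$.

In Construction 2.4 the triangle curves are exactly the glued central curves. By (1), each has $\delta=-1$.

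Suppose the fibre $X_0$ of a stable family has a point of the form (3). The index one cover of $\mathcal X$ there is an equivariant deformation of the index one cover $(xy=0)\subset\mathbb C^3$ of $X_0$ [Hac04, §3]. By the equivariant Morse lemma with parameters, $\mathcal X$ is locally
$$(xy=g(z,t))\subset\tfrac1n(\alpha,\beta,1,0),\qquad g(z,0)=0 .\tag{4}$$
If $g=0$, the family is trivial near the point. Otherwise $\mathcal X$ is normal there.

**Lemma 3.2.** *Let $D\subset X_0$ be a triangle curve. Assume that $D$ is negative, or that $\mathcal X$ is not normal at some point of $D$. Then the family is locally trivial along $D$, and $D$ extends to triangle curves in the nearby fibres with the same $\delta$.*

*Proof.* In (4) write $g=t^kh$ with $h(z,0)\ne0$, and put $k=\infty$ if $g=0$. At nearby general points of $D$ the total space is $xy=t^k$. So $k$ is independent of the chart and constant along $D$.

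Suppose $k<\infty$. Then $\mathcal X$ is normal along $D$, and we show that $\delta(D)\ge0$. Let $X'=(y=t=0)$ and $X''=(x=t=0)$ be the two branches of $X_0$ along $D$. In a chart, the functions vanishing to order at least $k$ along $X''$ form the ideal $I'=(x,t^k)$. By restriction, $I'$ surjects onto the conormal bundle $N'^*$ of $D$ in $X'$. Similarly $I''=(y,t^k)$ surjects onto $N''^*$.

For $u=u_1x+u_2t^k$ and $v=v_1y+v_2t^k$, the function $uv/t^k$ is holomorphic, and
$$(uv/t^k)|_D=(u_1v_1h)|_D .$$
The left side is independent of the chart, and the right side depends only on the images of $u$ and $v$ in the conormal bundles. So we obtain a non-zero map $N'^*\otimes N''^*\to\mathcal O_D$ away from the three special points.

Let $N$ be a common multiple of the three indices. The $N$-th power of this map sends $x^N\otimes y^N$ to $h^N$. It therefore extends over the special points to a non-zero map
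$$\mathcal O_{D'}(-ND')\otimes\mathcal O_{D''}(-ND'')\to\mathcal O_D .$$
The source has degree $-N\delta(D)$, so $\delta(D)\ge0$.

Thus either hypothesis forces $k=\infty$, which is local triviality. Near $D$, the non-normal locus of $\mathcal X$ is then smooth and proper over a small disc, and its fibres are triangle curves. The displayed line bundle extends over this family, so $\delta$ is constant. ∎

## 4. Degenerations

For a stable surface $X$, let $X^\dagger$ be its normalisation along all negative triangle curves. We define a weighted graph $\mathcal G(X)$. Its vertices are the connected components $W$ of $X^\dagger$, with weight $(K_X|_W)^2$. Each negative triangle curve gives an edge, joining the components which contain its two preimages.

**Proposition 4.1.** *In a stable family over a smooth connected curve, the weighted graphs $\mathcal G(X_t)$ are all isomorphic.*

*Proof.* Let $\bar{\mathcal X}$ be the normalisation of $\mathcal X$, with conductor $\mathcal B$. After a finite base change we may assume that, over the generic point of $T$, the components of $\mathcal B$ are geometrically irreducible and the different on their normalisations is supported in rational points.

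Let $D$ be a negative triangle curve in some fibre, with indices $n_1,n_2,n_3$. By Lemma 3.2 the family is locally trivial along $D$. So $D'$ and $D''$ lie on unique components $\mathcal D'$ and $\mathcal D''$ of $\mathcal B$, and they are connected components of the fibres of these surfaces. These fibres are connected, so $\mathcal D'\ne\mathcal D''$. Let $\mathcal D\subset\mathcal X$ be the common image.

Fix an arbitrary point $0\in T$. We claim that $C=\mathcal D\cap X_0$ is a triangle curve.

*Step 1: the double curve does not degenerate.* Let $S$ be the normalisation of $\mathcal D'$ and $\Theta$ the different on $S$, so that $K_S+\Theta$ is the pullback of $K_{\mathcal X}$. It is ample over $T$, and by adjunction $(S,\Theta+S_t)$ is log canonical for every $t$. So $(S,\Theta)\to T$ is a stable family of pairs. Its generic fibre is
$$\Big(\mathbb P^1,\ \sum_{i=1}^3\big(1-\tfrac1{n_i}\big)p_i\Big),\tag{5}$$
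where we may take $(p_1,p_2,p_3)=(0,1,\infty)$.

Stable families of pairs over a smooth curve with isomorphic generic fibres are isomorphic [Kol23, Ch. 2]. Therefore $(S,\Theta)$ is the product of (5) with $T$. In particular $C$ is irreducible.

*Step 2: the different on the special fibre.* The total space is not normal along $C$, so $X_0$ is singular along $C$ and has normal crossings at its general points. By (4), the family is locally trivial at these points. One of the two sheets of the conductor there belongs to $\mathcal D'$ and the other to $\mathcal D''$.

Hence the conductor $\bar B_0$ in the normalisation of $X_0$ has two distinct components $C'$ and $C''$ over $C$, and $S_0$ is the normalisation of $C'$.

Choose an even $m$ such that $\omega^{[m]}_{\mathcal X/T}$ is invertible, and let $\sigma$ be a local generator at any point of $C$. Its Poincaré residue along $\mathcal D'$ is a rational section of $\omega_{S/T}^{\otimes m}$, with divisor $-m\Theta$ by the definition of the different. Its restriction to $S_0$ is the residue of $\sigma|_{X_0}$ along $C'$; this can be checked at general points, where the family is trivial.

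Now $\sigma|_{X_0}$ generates $\omega_{X_0}^{[m]}$. So the different on the normalisation of $C'$ is $\Theta|_{S_0}$, which is the divisor in (5). The same holds for $C''$.

*Step 3: the singularities of the special fibre.* We use the classification of log canonical surface pairs with reduced boundary [Kol13, §3.3]. At a point where the different has coefficient less than $1$, the pair is $\frac1n(\alpha,1)$ with boundary $(x=0)$, and the coefficient is $1-\frac1n$.

By Step 2 this applies at every point of $C'$ and $C''$. So they are smooth connected components of $\bar B_0$, each passing through exactly three singular points. The gluing involution exchanges them and matches points of equal index. Gluing $\frac1n(\alpha,1)$ to $\frac1n(\beta,1)$ along their boundaries gives (3). This proves the claim.

By Lemma 3.2, the family is now locally trivial along all of $\mathcal D$, and $\delta(\mathcal D\cap X_t)$ is locally constant. So every fibre of $\mathcal D$ is a negative triangle curve.

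It follows that the negative triangle curves of all fibres sweep out finitely many disjoint surfaces, along which the family is locally trivial. Normalising along these surfaces gives a flat projective family with reduced fibres $X_t^\dagger$. Its Stein factorisation is étale over $T$. So the connected components of $X_t^\dagger$, their weights and their incidences are locally constant. ∎

**Corollary 4.2.** *The weighted graph $\mathcal G(X)$ is constant on each connected component of $\overline{\mathfrak M}_{a,b}$.*

*Proof.* The moduli space is projective and is the coarse space of a proper Deligne–Mumford stack [Kol23]. Two points of a connected component are therefore joined by a chain of curves, each covered by a smooth projective curve carrying a stable family. Now apply Proposition 4.1. ∎

## 5. Proof of Theorem A

The hypothesis says that $0\le b-1\le\lfloor a/2\rfloor+2$. By Proposition 2.5, any surface from Construction 2.4 with $K^2=a$, $q=0$ and $p_g=b-1$ is locally smoothable and lies in $\overline{\mathfrak M}{}^{\,0}_{a,b}$. By Corollary 4.2, it suffices to find such surfaces with different graphs.

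Let $0\le k\le a/2$ and put $n=a-2k$. Write $b-1=p+l$ with $0\le p\le\lfloor n/2\rfloor+2$ and $0\le l\le k$. Glue $n$ planes and $k$ joints of type $2$ as in Lemma 2.6. Attach a cap of type $0$ to each joint, using $l$ K3 caps and $k-l$ Enriques caps. The caps only add pendant edges to $\Delta$, so
$$K_X^2=n+k\left(\tfrac{17}{10}+\tfrac3{10}\right)=a,\qquad q(X)=0,\qquad p_g(X)=p+l=b-1 .$$
The graph $\mathcal G(X)$ has $k$ edges and $k+1$ vertices. This gives $\lfloor a/2\rfloor+1$ connected components. For $k=0$ the surface is Gorenstein.

If $a=1$, we also glue a cap of type $0$ to a cap of type $2$. Then $K_X^2=\frac3{10}+\frac7{10}=1$ and $q=0$. The genus $p_g$ is the number of K3 caps, which we can choose to be $b-1\in\{0,1,2\}$.

So for every $a$ there is a connected component whose graph has one edge and two vertices. Each of its surfaces contains a triangle curve, and so is not Gorenstein. Each has disconnected $X^\dagger$, and so is reducible. This proves (1) and the first bound in (2).

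For the second bound we may assume $r\ge1$. Choose non-negative integers with $n_0+\dots+n_r=a-3r$. Since
$$\sum_{i=0}^r\left(\lfloor n_i/2\rfloor+2\right)\ \ge\ \Big\lceil\frac{a+3}2\Big\rceil=\lfloor a/2\rfloor+2,$$
we can write $b-1=\sum p_i$ with $0\le p_i\le\lfloor n_i/2\rfloor+2$.

For each $i$, apply Lemma 2.6 with $p=p_i$ to $n_i$ planes and to joints of type $1$, using one joint if $i\in\{0,r\}$ and two otherwise. Glue the resulting $r+1$ pieces in a chain along their central curves. There are $2r$ joints of volume $\frac32$, and the new edges of $\Delta$ are bridges. So $K_X^2=a$, $q=0$ and $p_g=b-1$.

The graph $\mathcal G(X)$ is a path with weights
$$n_0+\tfrac32,\ \ n_1+3,\ \dots,\ n_{r-1}+3,\ \ n_r+\tfrac32 .$$
It determines $(n_0,\dots,n_r)$ up to reversal. There are $\binom{a-2r}{r}\ge\binom{2r}r$ such sequences, which proves (2). ∎

## 6. The Godeaux case

We take a closer look at the smallest example.

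**Proposition 6.1.** *Let $X$ be the union of Enriques caps of types $0$ and $2$. Then $X$ is a locally smoothable stable surface with $K_X^2=1$ and $p_g=q=0$. No chain of stable families connects it to an irreducible or a Gorenstein surface, and*
$$\pi_1(X)\cong\mathbb Z/2*\mathbb Z/2 .$$

*Proof.* Only the fundamental group remains to be computed. Blowing up a point and contracting trees of rational curves do not change the fundamental group, so each cap has fundamental group $\mathbb Z/2$. The caps meet in a $2$-sphere, and van Kampen's theorem applies. ∎

In contrast, the Gorenstein stable Godeaux surfaces with worse than canonical singularities all have finite fundamental group [FPR18].

**Remark 6.2.** Every normal surface and every Gorenstein surface has a graph without edges. So the invariant $\mathcal G$ does not separate the classical components from one another. In particular, Theorem A does not decide whether the closure of the locus of smooth surfaces is connected.

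## References

[Art62] M. Artin, *Some numerical criteria for contractability of curves on algebraic surfaces*, Amer. J. Math. 84 (1962).

[BHPV04] W. Barth, K. Hulek, C. Peters, A. Van de Ven, *Compact complex surfaces*, 2nd ed., Springer, 2004.

[CFPRR23] S. Coughlan, M. Franciosi, R. Pardini, J. Rana, S. Rollenske, *On T-divisors and intersections in the moduli space of stable surfaces $\overline{\mathfrak M}_{1,3}$*, J. London Math. Soc. 107 (2023).

[FPR18] M. Franciosi, R. Pardini, S. Rollenske, *Gorenstein stable Godeaux surfaces*, Selecta Math. 24 (2018).

[Fri83] R. Friedman, *Global smoothings of varieties with normal crossings*, Ann. of Math. 118 (1983).

[GPSZ24] P. Gallardo, G. Pearlstein, L. Schaffler, Z. Zhang, *Unimodal singularities and boundary divisors in the KSBA moduli of a class of Horikawa surfaces*, Math. Nachr. 297 (2024).

[Hac04] P. Hacking, *Compact moduli of plane curves*, Duke Math. J. 124 (2004).

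[Kol13] J. Kollár, *Singularities of the minimal model program*, Cambridge Univ. Press, 2013.

[Kol23] J. Kollár, *Families of varieties of general type*, Cambridge Univ. Press, 2023.

[KSB88] J. Kollár, N. Shepherd-Barron, *Threefolds and deformations of surface singularities*, Invent. Math. 91 (1988).

[LR16] W. Liu, S. Rollenske, *Geography of Gorenstein stable log surfaces*, Trans. Amer. Math. Soc. 368 (2016).

[vO06] M. van Opstall, *Stable degenerations of surfaces isogenous to a product of curves*, Proc. Amer. Math. Soc. 134 (2006).

[RR24] J. Rana, S. Rollenske, *Standard stable Horikawa surfaces*, Algebr. Geom. 11 (2024).

[Rei87] M. Reid, *Young person's guide to canonical singularities*, Proc. Sympos. Pure Math. 46 (1987).

[Rol16] S. Rollenske, *A new irreducible component of the moduli space of stable Godeaux surfaces*, Manuscripta Math. 149 (2016).

[Ste98] J. Stevens, *Degenerations of elliptic curves and equations for cusp singularities*, Math. Ann. 311 (1998).
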